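\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cl}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{clm}{Claim}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Almost isotropically expanding vacuum spacetimes]{Curvature decay and structure at infinity of almost isotropically expanding vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

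\begin{abstract}
In this paper, we determine the future asymptotics of the spatially closed four-dimensional vacuum spacetimes whose expansion is eventually almost isotropic. The hypothesis is a pointwise pinching, by an absolute constant, of the second fundamental form and the lapse gradient of one foliation. No symmetry, curvature bound or higher derivative bound is assumed. When the cosmological constant is positive, we prove that the spacetime is asymptotically de Sitter with a smooth conformal boundary. As an application, a spacetime with a Lipschitz conformal completion at a compact spacelike infinity also has a smooth one. When the cosmological constant vanishes, we prove that the spatial manifold is hyperbolic and that the spacetime is asymptotic to the Milne model.
\end{abstract}

\maketitle

\section{Introduction}
The de Sitter and Milne spacetimes are the basic models of an empty universe which expands forever at the same rate in all directions. A central problem in mathematical cosmology is to decide which solutions of the Einstein equations approach them. For de Sitter space, this is the subject of the cosmic no-hair conjecture.

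A \textit{vacuum spacetime} $(\M,\g)$ is a smooth time-oriented Lorentzian $4$-manifold with
\be
\Ric_{\g}=\Lambda\g .
\ee
We consider $\Lambda\geq0$ and rescale so that $\Lambda=3\kappa$ with $\kappa\in\{0,1\}$. The two models have the form $-dt^{2}+a(t)^{2}\gamma$, where $\gamma$ is flat for $\kappa=1$ and hyperbolic for $\kappa=0$. Their scale factor $a$ and Hubble rate $H=a'/a$ are
\be
(a,H)=(e^{t},1)\quad\text{if }\kappa=1,\qquad (a,H)=(t,1/t)\quad\text{if }\kappa=0.
\ee

Isotropy of the expansion is a condition on first derivatives of the metric, and one may ask whether it controls the Weyl tensor $W$. For spatially homogeneous models this question is classical, and the answer depends on the setting. Wald \cite{Wal83} proved convergence to de Sitter space for expanding Bianchi models other than type IX when $\Lambda>0$. When $\Lambda=0$, Wainwright-Hancock-Uggla \cite{WHU99} found perfect fluid models whose normalized shear tends to zero while the normalized Weyl tensor diverges. There are also spatially noncompact vacuum plane waves with arbitrarily small normalized shear which never approach the Milne model (see \cite{CH73, WE97}).

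Without symmetry, the known convergence theorems need control of many derivatives. The stability theorems of Friedrich \cite{F86}, Anderson \cite{A05} and Ringstr\"om \cite{Rin08} for $\Lambda>0$, and those of Andersson-Moncrief \cite{AM04, AM11} for $\Lambda=0$, require closeness to a background in a higher Sobolev norm. Rendall \cite{Ren04} derived full expansions at infinity from weighted bounds on all spatial derivatives of the metric and the shear. The large data results of Anderson \cite{A01}, Reiris \cite{Rei10} and Lott \cite{L18} on long-time limits use a scale-invariant curvature bound, which can fail \cite{Rin06}. On the other hand, Klainerman-Rodnianski \cite{KR10} and Wang \cite{Wan12} showed that the second fundamental form and the lapse gradient control the breakdown of a constant mean curvature foliation. Their estimates concern finite time intervals and give no decay.
\vskip0.2cm

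To our knowledge, it has remained open whether these first order quantities alone determine the geometry at infinity. We show that they do when they are close to their model values. Throughout, $\Sigma$ is a closed connected $3$-manifold and
\be\label{eq-foliation}
\M=[0,\infty)\times\Sigma,\qquad \g=-N^{2}ds^{2}+g_{s}.
\ee
The lapse $N>0$ is arbitrary. Let $T=N^{-1}\partial_{s}$ be the future unit normal of the leaves $\{s\}\times\Sigma$, and let $K=(2N)^{-1}\partial_{s}g_{s}$ be their second fundamental form. We assume that the proper time $t:=1+\int_{0}^{s}N$ tends to infinity along every integral curve of $T$. Tensors on $\M$ are measured with the Riemannian metric $\h:=\g+2T^{\flat}\otimes T^{\flat}$. The \textit{asymptotic anisotropy} of the foliation is
\be\label{eq-eta}
\eta:=\limsup_{t\rightarrow\infty}\ \frac{1}{H(t)}\left(|K-H(t)g_{s}|^{2}+|\nabla^{g_{s}}\log N|^{2}\right)^{1/2},
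\ee
where the upper limit is taken over all points of $\M$.

Our first result concerns a positive cosmological constant.

\begin{thm}\label{thm-dS}
There is an absolute constant $\ep_{0}>0$ with the following property. Let $(\M,\g)$ be a vacuum spacetime as above with $\Lambda=3$ and $\eta<\ep_{0}$. Then the future of some leaf is isometric to $(0,x_{0}]\times\Sigma$ with the metric
\be
\g=\frac{-dx^{2}+\gamma(x)}{x^{2}},
\ee
where $\gamma(x)$ is a family of Riemannian metrics which is smooth on $[0,x_{0}]\times\Sigma$. Moreover, $|W|=O(x^{3})$.
\end{thm}

Conversely, the level sets of $x$ have $\eta=0$. Theorem \ref{thm-dS} therefore characterizes the vacuum spacetimes with a smooth compact future conformal boundary. It does not prove the cosmic no-hair conjecture, since approximate isotropy is assumed. It shows that no further information is needed once that is known.

The main difficulty is that the curvature is not assumed to be small at any time. In the energy estimate for $\nabla W$, one must therefore control the cubic term $\int|W|^{2}|\nabla W|$ without a bootstrap assumption. By the Ricci identity, $W(\cdot,\cdot,\cdot,T)$ is the derivative of a small tensor up to a small error. Integration by parts in space and time then gives an $L^{4}$ bound for $W$ with a small constant. Munteanu-Wang \cite{MW11} used a similar integration by parts for $\Rm(\cdot,\cdot,\cdot,\nabla f)$ on Ricci solitons. We also need Sobolev inequalities before any curvature bound is available. We obtain them by comparing the metrics of level sets along a flow, a device which Chan-Hsiao \cite{CH25} used for volume lower bounds on solitons. This costs a small power of $a$, which the decay of the Bel-Robinson energy absorbs.
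\vskip0.2cm

Theorem \ref{thm-dS} yields a regularity result for conformal infinity.

\begin{cl}\label{cl-Lipschitz}
Let $\g$ be a smooth vacuum metric with $\Lambda=3$ on $(0,1]\times\Sigma$, and let $r$ be the first coordinate. Suppose that $\bar\g=r^{2}\g$ extends to a continuous Lorentzian metric on $[0,1]\times\Sigma$ for which $\{r=0\}$ is spacelike. If $\bar\g$ is Lipschitz, or more generally if $r|\partial\bar\g|\rightarrow0$ uniformly as $r\rightarrow0$, then the conclusion of Theorem \ref{thm-dS} holds at this end.
\end{cl}

\begin{rmk}
For Riemannian Einstein metrics, Chru\'sciel-Delay-Lee-Skinner \cite{CDLS05} proved boundary regularity of $C^{2}$ conformal compactifications whose boundary metric is smooth. In Corollary \ref{cl-Lipschitz}, smoothness of the boundary metric is part of the conclusion. The smooth structure of the new completion at the boundary need not be the given one.
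\end{rmk}

When $\Lambda=0$, the same hypothesis also restricts the topology.

\begin{thm}\label{thm-Milne}
Let $(\M,\g)$ be a vacuum spacetime as above with $\Lambda=0$ and $\eta<\ep_{0}$. Then the future of some leaf is isometric to $[1,\infty)\times\Sigma$ with the metric
\be
\g=-d\tau^{2}+\tau^{2}\gamma(\tau),
\ee
where $\gamma(\tau)$ converges in $C^{\infty}$ to a metric of constant curvature $-1$. In particular, $\Sigma$ is hyperbolic. Moreover, $|{\Rm_{\g}}|=O(\tau^{-3+\delta})$ for every $\delta>0$.
\end{thm}

For freely falling observers, only the trace-free part $\hat K$ of $K$ has to be controlled.

\begin{cl}\label{cl-shear}
Let $\g=-dt^{2}+g_{t}$ be a vacuum metric on $[1,\infty)\times\Sigma$. Suppose that $\tr K>0$ and $|\hat K|\leq\frac{\ep_{0}}{9}\tr K$ for all large $t$. Then the conclusion of Theorem \ref{thm-dS} holds if $\Lambda=3$, and that of Theorem \ref{thm-Milne} holds if $\Lambda=0$.
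\end{cl}

\begin{rmk}
The condition $\eta<\ep_{0}$ cannot be weakened to $\eta<\infty$. The Nariai spacetime on $S^{1}\times S^{2}$ and the Kasner spacetimes on $T^{3}$ are counterexamples. We do not know the optimal value of $\ep_{0}$.
\end{rmk}

Section \ref{sec-pre} collects facts about the level sets of $t$ and about Weyl fields. Section \ref{sec-int} contains the integral estimate and the resulting curvature decay. The theorems and corollaries are proved in Sections \ref{sec-dS} and \ref{sec-Milne}.

\section{Preliminaries}\label{sec-pre}
Using $t$ as a coordinate, we have $\M=[1,\infty)\times\Sigma$ and $T=\partial_{t}$. Put $\Pi:=\g+T^{\flat}\otimes T^{\flat}$ and define $\pi$ by
\be\label{eq-pi}
\nabla_{\alpha}T_{\beta}=H(\Pi_{\alpha\beta}+\pi_{\alpha\beta}),
\ee
where $\nabla$ is the connection of $\g$. Then $\pi(\cdot,T)=0$ and $\eta=\limsup|\pi|$. Fix $\ep$ with $\eta<\ep\leq\ep_{0}$. The number $\ep_{0}$ will be decreased finitely many times, and all estimates are asserted for sufficiently large $t$. We use two kinds of constants, both of which may change between occurrences:
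\begin{itemize}
\item $c$ is an absolute constant, as are the constants in $O(\cdot)$ in Sections \ref{sec-pre} and \ref{sec-int};
\item $C$ may depend on the spacetime, the foliation and $\ep$, but not on time.
\end{itemize}
Thus $|\pi|\leq\ep$ and $|\nabla T|+|\nabla\h|\leq cH$. Note also that
\be\label{eq-H}
H'=\kappa-H^{2}=-(1-\kappa)H^{2}.
\ee
The estimates can be proved on a double cover, so we may take $\Sigma$ to be oriented.

\subsection{Level sets of proper time}
The level sets $\Sigma_{t}$ of $t$ need not be the leaves of (\ref{eq-foliation}). We give $\Sigma_{t}$ the Riemannian metric $\Pi|_{\Sigma_{t}}$, with measure $d\mu$. Until Section \ref{sec-dS}, integrals and $L^{p}$ norms refer to $(\Sigma_{t},d\mu)$. The volume form of $\g$ is $dt\wedge d\mu$, so every vector field $X$ satisfies
\be\label{eq-div}
\frac{d}{dt}\int dt(X)=\int\dv X.
\ee

\begin{lm}\label{lm-level}
We have $|dt+T^{\flat}|\leq2\ep$. Moreover, every tensor $U$ on $\M$ of rank at most five satisfies
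\begin{align}
\|U\|_{6}&\leq Ca^{c\ep}\left(\|\nabla U\|_{2}+H\|U\|_{2}\right),\label{eq-sob1}\\
\|U\|_{\infty}^{2}&\leq Ca^{c\ep}\|U\|_{6}\left(\|\nabla U\|_{6}+H\|U\|_{6}\right).\label{eq-sob2}
\end{align}
\end{lm}
\begin{proof}[Proof of Lemma \ref{lm-level}]
Regard $\Pi$ as a metric on the quotient of the tangent bundle by $T$. By (\ref{eq-pi}),
\be\label{eq-LiePi}
2(1-\ep)H\Pi\leq\mathcal{L}_{T}\Pi\leq2(1+\ep)H\Pi.
\ee
The form $\xi:=dt+T^{\flat}$ annihilates $T$, and $\mathcal{L}_{T}\xi=(\nabla_{T}T)^{\flat}$. Hence
\[
\partial_{t}|\xi|^{2}\leq-2(1-\ep)H|\xi|^{2}+2\ep H|\xi|.
\]
Since $\int^{\infty}H\,dt=\infty$, we get $|\xi|\leq2\ep$ for large $t$.

Fix a metric $\gamma_{0}$ on $\Sigma$. By scaling, functions on $(\Sigma,a^{2}\gamma_{0})$ satisfy
\[
\|u\|_{6}\leq C(\|du\|_{2}+a^{-1}\|u\|_{2}),\qquad
\|u\|_{\infty}^{2}\leq C\|u\|_{6}(\|du\|_{6}+a^{-1}\|u\|_{6}).
\]
By (\ref{eq-LiePi}), the metrics $\Pi|_{\Sigma_{t}}$ and $a^{2}\gamma_{0}$ are bi-Lipschitz with constant $Ca^{\ep}$. So the same inequalities hold on $\Sigma_{t}$ with the constant $Ca^{c\ep}$. We apply them to $u=|U|$, using that $a^{-1}\leq H$, that $\h\leq2\Pi$ on $T\Sigma_{t}$, and that $|d|U||\leq|\nabla U|+cH|U|$.
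\end{proof}

\subsection{Weyl fields}
A \textit{Weyl field} is a tensor $U$ with the algebraic symmetries of the Weyl tensor. Its left and right Hodge duals agree and form a Weyl field ${}^{*}U$. It is determined algebraically by $T$ and the tensors
\[
E=U(T,\cdot,T,\cdot),\qquad B={}^{*}U(T,\cdot,T,\cdot),
\]
and $|U|^{2}=8(|E|^{2}+|B|^{2})$. We write $(\dv U)_{\beta\mu\nu}=\nabla^{\alpha}U_{\alpha\beta\mu\nu}$. By duality, both $\dv{}^{*}U$ and $\nabla_{[\lambda}U_{\alpha\beta]\mu\nu}$ are $O(|{\dv U}|)$. The Bel-Robinson tensor of $U$ is
\[
Q_{\alpha\beta\mu\nu}=U_{\alpha\lambda\mu\rho}U_{\beta}{}^{\lambda}{}_{\nu}{}^{\rho}+{}^{*}U_{\alpha\lambda\mu\rho}{}^{*}U_{\beta}{}^{\lambda}{}_{\nu}{}^{\rho}.
\]
It is totally symmetric and trace-free, and $Q(T,T,T,T)=|U|^{2}/8$. Its divergence is $\mathcal{B}(U,\dv U)$ for a universal bilinear map $\mathcal{B}$. See \cite[Chapter 7]{CK93} for these facts. Define
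\[
\Q[U]:=\int dt(X),\qquad X^{\alpha}:=-Q^{\alpha}{}_{\beta\mu\nu}T^{\beta}T^{\mu}T^{\nu}.
\]
By Lemma \ref{lm-level}, $\Q[U]=(1+O(\ep))\|U\|_{2}^{2}/8$. The next lemma records the damping caused by the expansion (compare \cite{AM04}).

\begin{lm}\label{lm-BR}
If $\dv U=jH\,\iota_{T}U+F$ with $j\in\{0,1,2\}$, then
\be
\frac{d}{dt}\Q[U]\leq-(3+2j-c\ep)H\,\Q[U]+c\int|U||F|.
\ee
\end{lm}
\begin{proof}[Proof of Lemma \ref{lm-BR}]
Replacing $U$ by $fU$ multiplies $Q$ by $f^{2}$. Comparing divergences shows that $\mathcal{B}(U,\iota_{V}U)=2\iota_{V}Q$ for every vector $V$. Since $Q$ is trace-free, the contraction of $Q(\cdot,\cdot,T,T)$ with $\Pi$ is $Q(T,T,T,T)$. Therefore
\[
\dv X=-(2j+3)H\,Q(T,T,T,T)+O(\ep H|U|^{2}+|U||F|),
\]
and we conclude by (\ref{eq-div}).
\end{proof}

We shall apply this to the Weyl fields
\[
U_{0}:=W,\qquad U_{1}:=T^{\mu}\nabla_{\mu}W,\qquad U_{2}:=T^{\mu}T^{\nu}\nabla_{\mu}\nabla_{\nu}W.
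\]
Put $\cR:=H^{2}+|W|$. The Einstein equations give $|{\Rm_{\g}}|\leq c\cR$, $\nabla\Rm_{\g}=\nabla W$ and $\dv W=0$.

\begin{lm}\label{lm-comm}
We have $\dv U_{j}=jH\,\iota_{T}U_{j}+F_{j}$, where $F_{0}=0$ and
\[
|F_{1}|\leq c\left(\ep H|\nabla W|+\cR|W|\right),\qquad
|F_{2}|\leq c\left(\ep H|\nabla^{2}W|+\cR|\nabla W|+H\cR|W|\right).
\]
\end{lm}
\begin{proof}[Proof of Lemma \ref{lm-comm}]
When the divergence falls on a factor $T^{\mu}$, it produces $H(T^{\alpha}T^{\mu}+\pi^{\alpha\mu}+\g^{\alpha\mu})$. The first summand contributes $H\iota_{T}U_{j}$, and the second contributes $O(\ep H|\nabla^{j}W|)$. In all remaining terms, a derivative index is contracted with the first index of $W$. We commute that derivative to the innermost position and use $\dv W=0$. The commutators are the terms containing $\cR$.
\end{proof}

\section{The integral estimate on the Weyl tensor}\label{sec-int}
We have no bound on $\nabla\pi$, nor on the second fundamental form of $\Sigma_{t}$. The following div-curl estimate uses neither.

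\begin{prop}\label{prop-elliptic}
Let $U$ be a Weyl field, possibly with one additional free index. Then
\be
\int|\nabla U|^{2}\leq c\int\left(|\nabla_{T}U|^{2}+|{\dv U}|^{2}+\cR|U|^{2}\right).
\ee
\end{prop}
\begin{proof}[Proof of Proposition \ref{prop-elliptic}]
We have $|\nabla U|\leq c(|\nabla E|+|\nabla B|+H|U|)$. By duality, it suffices to estimate $\nabla E$. We display only the first index of $E$, and $\langle\cdot,\cdot\rangle$ denotes contraction of the other indices with $\h$. Take an orthonormal frame with $e_{0}=T$, and let $i,j\in\{1,2,3\}$. The facts recalled above show that
\[
\nabla_{0}E,\qquad\nabla_{i}E_{0},\qquad\sum_{i}\nabla_{i}E_{i},\qquad\nabla_{i}E_{j}-\nabla_{j}E_{i}
\]
are all $O(|\nabla_{T}U|+|{\dv U}|+H|U|)$. Furthermore,
\[
\sum_{i,j}|\nabla_{i}E_{j}|^{2}=\frac12\sum_{i,j}|\nabla_{i}E_{j}-\nabla_{j}E_{i}|^{2}+\Big|\sum_{i}\nabla_{i}E_{i}\Big|^{2}+\mathcal{N},
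\]
where
\[
\mathcal{N}:=\sum_{i,j}\left(\langle\nabla_{i}E_{j},\nabla_{j}E_{i}\rangle-\langle\nabla_{i}E_{i},\nabla_{j}E_{j}\rangle\right).
\]

Let $Z^{\rho\alpha\beta\mu\nu}$ be the alternating sum of $T^{\rho}\Pi^{\alpha\nu}\Pi^{\beta\mu}$ over the six permutations of $\rho,\alpha,\beta$. Define the two-form
\[
\Omega^{\rho\alpha}:=Z^{\rho\alpha\beta\mu\nu}\langle E_{\mu},\nabla_{\beta}E_{\nu}\rangle.
\]
Second derivatives of $E$ enter its divergence only through a commutator. Since $dt=-T^{\flat}+O(\ep)$, it follows that
\[
(dt)_{\rho}\nabla_{\alpha}\Omega^{\rho\alpha}=\mathcal{N}+O\left(\ep|\nabla E|^{2}+H|E||\nabla E|+\cR|E|^{2}\right).
\]
The integral of the left side is $\pm\int_{\Sigma_{t}}d(*\Omega)=0$. The result follows by absorbing the terms with $\nabla E$.
\end{proof}

The next estimate takes the place of a smallness assumption on the curvature.

\begin{prop}\label{prop-L4}
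There is a smooth function $b(t)$ with $|b|\leq c\ep H\int|W|^{3}$ such that
\be
\int|W|^{4}\leq\frac{db}{dt}+c\ep^{2}H^{2}\int\left(|\nabla W|^{2}+H^{2}|W|^{2}\right).
\ee
\end{prop}
\begin{proof}[Proof of Proposition \ref{prop-L4}]
Put $S_{\alpha\beta\mu}:=W_{\alpha\beta\mu\nu}T^{\nu}$ and $p:=H\pi$. In terms of the tensors $E,B$ of $W$, we have $|S|^{2}=2(|E|^{2}+|B|^{2})$, so $|W|=2|S|$. The Ricci identity reads
\[
\nabla_{\alpha}\nabla_{\beta}T_{\mu}-\nabla_{\beta}\nabla_{\alpha}T_{\mu}=S_{\alpha\beta\mu}+\kappa(T_{\beta}\Pi_{\alpha\mu}-T_{\alpha}\Pi_{\beta\mu}).
\]
By (\ref{eq-pi}) and Lemma \ref{lm-level},
\[
\nabla_{\alpha}(H\Pi_{\beta\mu})-\nabla_{\beta}(H\Pi_{\alpha\mu})=(H'+H^{2})(T_{\beta}\Pi_{\alpha\mu}-T_{\alpha}\Pi_{\beta\mu})+O(\ep H^{2}).
\]
Subtracting and using (\ref{eq-H}), we obtain
\be\label{eq-S}
S_{\alpha\beta\mu}=\nabla_{\alpha}p_{\beta\mu}-\nabla_{\beta}p_{\alpha\mu}+O(\ep H^{2}).
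\ee

Let $\tilde S$ be $S$ with its indices raised by $\h$, and set $Y^{\alpha}:=2|S|^{2}\tilde S^{\alpha\beta\mu}p_{\beta\mu}$. We contract (\ref{eq-S}) with $|S|^{2}\tilde S$. Since $|p|\leq\ep H$, this gives
\[
|S|^{4}\leq\dv Y+c\ep H|S|^{2}\left(|\nabla W|+H|W|\right).
\]
By Young's inequality,
\[
|S|^{4}\leq2\dv Y+c\ep^{2}H^{2}\left(|\nabla W|^{2}+H^{2}|W|^{2}\right).
\]
In view of (\ref{eq-div}), we may take $b:=32\int dt(Y)$.
\end{proof}

These two propositions lead to pointwise decay.

\begin{thm}\label{thm-decay}
If $\eta<\ep\leq\ep_{0}$, then
\be
|W|\leq CH^{2}a^{-1-\frac{\kappa}{2}+c\ep}.
\ee
\end{thm}
\begin{proof}[Proof of Theorem \ref{thm-decay}]
A dot denotes $H^{-1}\frac{d}{dt}$, the derivative with respect to $\log a$. Put $\omega:=2+\kappa$ and
\[
e_{j}:=H^{-1-2j}\int|\nabla^{j}W|^{2},\qquad q_{j}:=H^{-1-2j}\Q[U_{j}].
\]
Then $q_{j}\leq ce_{j}$ and $e_{0}\leq cq_{0}$. Since $3+2j-(1-\kappa)(1+2j)\geq\omega$, Lemmas \ref{lm-BR} and \ref{lm-comm} give
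\be\label{eq-qj}
\dot q_{j}\leq-(\omega-c\ep)q_{j}+cH^{-2-2j}\int|U_{j}||F_{j}|.
\ee
For $j=0$, this yields
\be\label{eq-e0}
e_{0}\leq Ca^{-\omega+c\ep}.
\ee

\begin{clm}\label{clm-e1}
We have $e_{1}\leq Ca^{-\omega+c\ep}$.
\end{clm}
\begin{proof}[Proof of Claim \ref{clm-e1}]
Let $I:=H^{-3}\int|W|^{3}$. By H\"older's inequality, (\ref{eq-sob1}) and Young's inequality,
\[
I\leq Ca^{c\ep}e_{0}^{3/4}(e_{0}+e_{1})^{3/4}\leq\ep(e_{0}+e_{1})+Ca^{c\ep}e_{0}^{3}.
\]
By (\ref{eq-e0}), $a^{c\ep}e_{0}^{2}\rightarrow0$. So $I\leq\ep e_{1}+e_{0}$ for large $t$. Proposition \ref{prop-elliptic} gives $e_{1}\leq c(q_{1}+e_{0}+I)$, and hence
\be\label{eq-e1q1}
e_{1}\leq c(q_{1}+e_{0}),\qquad I\leq c\ep q_{1}+ce_{0}.
\ee

Put $\mathfrak{b}:=\ep^{-1}H^{-4}b$, so that $|\mathfrak{b}|\leq cI$. By Proposition \ref{prop-L4} and (\ref{eq-H}),
\[
\ep^{-1}H^{-5}\int|W|^{4}\leq\dot{\mathfrak{b}}+cI+c\ep(e_{0}+e_{1}).
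\]
On the other hand, (\ref{eq-qj}), Lemma \ref{lm-comm} and Young's inequality give
\[
\dot q_{1}\leq-(\omega-c\ep)q_{1}+c\ep e_{1}+Ce_{0}+\ep^{-1}H^{-5}\int|W|^{4}.
\]
Let $y:=q_{1}-\mathfrak{b}$. Combining the last two inequalities with (\ref{eq-e1q1}), we find
\[
\dot y\leq-(\omega-c\ep)q_{1}+Ce_{0},\qquad|y-q_{1}|\leq c\ep q_{1}+ce_{0}.
\]
Thus $\dot y\leq-\frac{\omega-c\ep}{1+c\ep}\,y+Ce_{0}$. Gronwall's inequality and (\ref{eq-e0}) give $y\leq Ca^{-\omega+c\ep}$. Since $q_{1}\leq2(y+ce_{0})$, the claim follows from (\ref{eq-e1q1}).
\end{proof}

It remains to estimate two derivatives. Put $w:=H^{-2}\|W\|_{\infty}$. By (\ref{eq-sob1}) and (\ref{eq-sob2}),
\be\label{eq-w}
w^{2}\leq Ca^{c\ep}(e_{0}+e_{1}+e_{2}).
\ee
Since $a^{c\ep}(e_{0}+e_{1})\rightarrow0$, for large $t$ we have
\be\label{eq-wsmall}
w^{2}(e_{0}+e_{1})\leq\ep^{2}(e_{0}+e_{1}+e_{2}).
\ee

Regard $\nabla W$ as a Weyl field with an additional index. The four tensors
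\[
\dv(\nabla W),\qquad\nabla_{T}(\nabla W)-\nabla U_{1},\qquad\dv U_{1},\qquad\nabla_{T}U_{1}-U_{2}
\]
are $O(H|\nabla W|+\cR|W|)$, and $\cR\leq(1+w)H^{2}$. Applying Proposition \ref{prop-elliptic} to $\nabla W$ and then to $U_{1}$, we get
\[
e_{2}\leq cq_{2}+c(1+w^{2})(e_{0}+e_{1}).
\]
By (\ref{eq-wsmall}), this improves to $e_{2}\leq c(q_{2}+e_{0}+e_{1})$. Now (\ref{eq-qj}), Lemma \ref{lm-comm} and (\ref{eq-wsmall}) imply
\[
\begin{aligned}
\dot q_{2}&\leq-(\omega-c\ep)q_{2}+cq_{2}^{1/2}\left(\ep e_{2}^{1/2}+(1+w)(e_{0}+e_{1})^{1/2}\right)\\
&\leq-(\omega-c\ep)q_{2}+C(e_{0}+e_{1}).
\end{aligned}
\]
Hence $e_{2}\leq Ca^{-\omega+c\ep}$, and (\ref{eq-w}) finishes the proof.
\end{proof}

\begin{rmk}
So far we have not used that $T$ is orthogonal to a foliation. Theorem \ref{thm-decay} holds for every unit timelike field $T=\partial_{t}$ on $[1,\infty)\times\Sigma$ with $\limsup|\pi|<\ep$. In particular, the observers may rotate.
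\end{rmk}

\section{Main Theorems - de Sitter case}\label{sec-dS}
Higher derivatives of the given foliation are not controlled, so we replace it by a geodesic one. The two propositions below hold for both values of $\kappa$. We take $\ep=\ep_{0}$ so small that Theorem \ref{thm-decay} gives $|W|\leq CH^{2}a^{-3/4-\kappa/2}$. Set $\sigma:=6/5$ if $\kappa=1$, and $\sigma:=3/4$ if $\kappa=0$.

\begin{prop}\label{prop-Gauss}
Suppose that $\eta<\ep_{0}$. Then the future of some leaf is isometric to $([1,\infty)\times\Sigma,-d\tau^{2}+g(\tau))$. If the shape operator of the level sets of $\tau$ is written as $K=H(\tau)(\Id+k)$, then
\be\label{eq-kdecay}
|k|+H(\tau)^{-2}|W|\leq Ca(\tau)^{-\sigma}.
\ee
\end{prop}
\begin{proof}[Proof of Proposition \ref{prop-Gauss}]
The sublevel sets of $t$ are compact, so we can choose a leaf $L$ on which $t$ is as large as we wish. Consider a future unit speed geodesic normal to $L$, with parameter $\tau\geq1$ and velocity $V$. Put $v^{2}:=\Pi(V,V)$, so that $-\g(V,T)=\sqrt{1+v^{2}}$ and $v(1)=0$. By (\ref{eq-pi}),
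\[
\frac{d}{d\tau}\sqrt{1+v^{2}}=-H\left(v^{2}+\pi(V,V)\right)\leq-Hv\left(v-\ep\sqrt{1+2v^{2}}\right).
\]
Hence $v\leq2\ep$, and Lemma \ref{lm-level} gives
\be\label{eq-ttau}
|dt(V)-1|\leq6\ep^{2}.
\ee
Thus $t$ increases along the geodesic, which stays in the region where our estimates hold and is future complete. The norms defined by $V$ and by $T$ are uniformly equivalent. The bound for $W$ in (\ref{eq-kdecay}) now follows from (\ref{eq-ttau}).

Up to the first focal point, the shape operator of the level sets of $\tau$ solves
\be\label{eq-Riccati}
\partial_{\tau}K+K^{2}=\kappa\Id-\mathcal{E},
\ee
where $\mathcal{E}$ is the electric part of $W$ with respect to $V$. It is symmetric and trace-free, and $|\mathcal{E}|/H(t)^{2}$ is as small as we wish. Initially,
\be\label{eq-Kpinch}
\tfrac12H(t)\Id<K<2H(t)\Id.
\ee
By (\ref{eq-H}), (\ref{eq-ttau}) and (\ref{eq-Riccati}), an eigenvalue of $K/H(t)$ is strictly increasing when it equals $1/2$, and strictly decreasing when it equals $2$. So (\ref{eq-Kpinch}) persists, and there are no focal points.

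The normal exponential map is therefore a local diffeomorphism from $[1,\infty)\times L$ to the future of $L$. It is proper by (\ref{eq-ttau}). Since $s$ increases along future timelike curves, the preimage of $L$ is $\{1\}\times L$. Hence it is a covering with one sheet, that is, a diffeomorphism.

Finally, with $H=H(\tau)$, equation (\ref{eq-Riccati}) becomes
\be\label{eq-Riccati2}
H^{-1}\partial_{\tau}k=-(1+\kappa)k-k^{2}-H^{-2}\mathcal{E}.
\ee
By (\ref{eq-ttau}) and (\ref{eq-Kpinch}), the eigenvalues of $(1+\kappa)\Id+k$ have a positive lower bound. Pairing (\ref{eq-Riccati2}) with $k$ shows first that $k\rightarrow0$ uniformly. Since $\sigma<1+\kappa$, it then shows that $|k|\leq Ca^{-\sigma}$.
\end{proof}

For the rest of the paper, $a$ and $H$ are evaluated at $\tau$ unless stated otherwise, and a dot denotes $H^{-1}\partial_{\tau}$. Let $\gamma:=a^{-2}g$, with Levi-Civita connection $D$. Norms, integrals and the raising of indices on $\Sigma$ refer to $\gamma$.

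\begin{prop}\label{prop-smooth}
The metrics $\gamma(\tau)$ converge in $C^{\infty}$ to a Riemannian metric $\gamma_{\infty}$. For every $\sigma'<\sigma$ and every $j$, we have $\|k\|_{C^{j}}=O(a^{-\sigma'})$.
\end{prop}
\begin{proof}[Proof of Proposition \ref{prop-smooth}]
Since $\dot\gamma=2k$, the bound (\ref{eq-kdecay}) shows that the metrics $\gamma(\tau)$ are uniformly equivalent. We shall prove that higher order energies grow at a rate independent of the order, and then interpolate. This scheme is used for big bang singularities in \cite{FRS23}; see also \cite{FL23} for energy estimates in geodesic gauge.

Put $\theta:=(aH)^{-1}$ and $P:=\theta\Ric_{\gamma}$, regarded as an endomorphism. The Gauss equation is
\be\label{eq-Gauss}
\Ric_{g}=2\kappa\Id+K^{2}-(\tr K)K+\mathcal{E}.
\ee
Together with (\ref{eq-kdecay}), it shows that $P$ is bounded. For $\kappa=1$, this uses $\sigma>1$. From (\ref{eq-Riccati2}), (\ref{eq-Gauss}) and the Codazzi equation, we get
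\begin{align}
\dot k&=-\theta P-(2+\kappa)k-(\tr k)(\Id+k)-2(1-\kappa)\Id,\label{eq-k}\\
\theta\tr P&=|k|^{2}-(\tr k)^{2}-4\tr k-6(1-\kappa),\label{eq-Ham}\\
\dv k&=D\tr k.\label{eq-mom}
\end{align}
In dimension three, $\theta\Rm_{\gamma}$ is a linear function of $P$. The variation formula for the Ricci tensor and (\ref{eq-mom}) therefore give
\be\label{eq-P}
\dot P=-\kappa P+\theta(-\Delta k+D^{2}\tr k)+P*k,
\ee
where $*$ denotes a linear combination of contractions.

We recall Hamilton's interpolation inequality \cite[Corollary 12.6]{H82}. For a tensor $A$ on a closed manifold and $1\leq j\leq m$,
\be\label{eq-interp}
\|D^{j}A\|_{2m/j}\leq c_{m}\|A\|_{\infty}^{1-j/m}\|D^{m}A\|_{2}^{j/m},
\ee
with $c_{m}$ independent of the metric. By H\"older's inequality, for $i+j=m$,
\be\label{eq-tame}
\|D^{i}A*D^{j}A'\|_{2}\leq c_{m}\left(\|A\|_{\infty}\|D^{m}A'\|_{2}+\|A'\|_{\infty}\|D^{m}A\|_{2}\right).
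\ee

Set $\F_{-1}:=\int|k|^{2}$ and $\F_{m}:=\int(|D^{m}P|^{2}+|D^{m+1}k|^{2})$ for $m\geq0$.

\begin{clm}\label{clm-F}
For every $m$, we have $\F_{m}\leq C_{m}a^{4}$.
\end{clm}
\begin{proof}[Proof of Claim \ref{clm-F}]
Let $G$ stand for any sum of terms of the following three types:
\begin{itemize}
\item $D^{i}P*D^{j}k$ with $i+j=m$;
\item $D^{i}k*D^{j}k$ with $i+j=m+1$;
\item $D^{i}P*D^{j}P$ with $i+j=m-1$.
\end{itemize}
Since $P$ is bounded, (\ref{eq-tame}) gives
\[
\|G\|_{2}\leq C_{m}\left(\|k\|_{\infty}\F_{m}^{1/2}+\F_{m-1}^{1/2}\right).
\]
We differentiate (\ref{eq-k}) and (\ref{eq-P}), recalling that the time derivative of the connection is linear in $Dk$. This yields
\[
\begin{aligned}
(D^{m}P)^{\displaystyle\cdot}&=-\kappa D^{m}P-\theta\Delta D^{m}k+\theta D^{m}D^{2}\tr k+G,\\
(D^{m+1}k)^{\displaystyle\cdot}&=-\theta D^{m+1}P-(2+\kappa)D^{m+1}k-(D^{m+1}\tr k)\otimes\Id+G.
\end{aligned}
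\]
In $\dot\F_{m}$, the terms containing $\Delta D^{m}k$ and $D^{m+1}P$ cancel after integration by parts. To treat the Hessian term, we commute derivatives and use the contracted Bianchi identity and (\ref{eq-Ham}):
\[
\begin{aligned}
\theta D^{m}D_{i}D_{j}\tr k&=\theta D_{i}D^{m}D_{j}\tr k+G,\\
\theta D^{i}D^{m}P_{ij}&=\tfrac12D^{m}D_{j}(\theta\tr P)+G=-2D^{m}D_{j}\tr k+G.
\end{aligned}
\]
Here $i,j$ are tensor indices. Another integration by parts gives
\[
2\theta\int\langle D^{m}P,D^{m}D^{2}\tr k\rangle\leq4\int|D^{m+1}\tr k|^{2}+C_{m}\|G\|_{2}\F_{m}^{1/2}.
\]

The variation of the norms and of the measure contributes at most $C_{m}\|k\|_{\infty}\F_{m}$. Since $|D^{m+1}\tr k|^{2}\leq3|D^{m+1}k|^{2}$, we arrive at
\[
\dot\F_{m}\leq\left(2+C_{m}\|k\|_{\infty}\right)\F_{m}+C_{m}\F_{m}^{1/2}\F_{m-1}^{1/2}\leq3\F_{m}+C_{m}\F_{m-1}
\]
for $\tau$ large depending on $m$. As $\F_{-1}$ is bounded, the claim follows by induction.
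\end{proof}

Fix $j$ and $\sigma'\in(0,\sigma)$. We apply (\ref{eq-interp}) to $k$ with $m$ very large. By (\ref{eq-kdecay}) and Claim \ref{clm-F},
\[
\|D^{j}k\|_{4}+\|D^{j+1}k\|_{4}=O(a^{-\sigma'}).
\]
The embedding $W^{1,4}\subset L^{\infty}$ for functions has a uniform constant, because the metrics are uniformly equivalent. Applying it to $|D^{j}k|$ gives $\|D^{j}k\|_{\infty}=O(a^{-\sigma'})$. Hence $\int^{\infty}\|D^{j}\partial_{\tau}\gamma\|_{\infty}\,d\tau<\infty$ for every $j$. This implies smooth convergence to a Riemannian metric \cite[Appendix A]{B10}. In particular, the bounds for $k$ also hold in fixed $C^{j}$ norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-dS}]
Let $\kappa=1$ and $x:=e^{-\tau}$, so that $\g=x^{-2}(-dx^{2}+\gamma)$. We regard $k$ and $\Ric_{\gamma}$ as endomorphisms and denote their trace-free parts by $\hat k$ and $\hat R$. By (\ref{eq-Riccati2}) and (\ref{eq-k}),
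\be\label{eq-ODE}
\partial_{\tau}\tr k=-2\tr k-|k|^{2},\qquad\partial_{\tau}\hat k=-3\hat k-x^{2}\hat R-(\tr k)\hat k.
\ee
We use Proposition \ref{prop-smooth} with some $\sigma'>1$ and integrate these equations. It follows that $\ell:=x^{-2}k$ is bounded in every $C^{j}(\Sigma)$.

Since $\partial_{x}\gamma=-2x\gamma\ell$, we have $\partial_{x}\hat R=x\mathcal{D}_{\gamma}\ell$. Here $\mathcal{D}_{\gamma}$ is a linear second order operator on $\Sigma$, whose coefficients depend smoothly on $\gamma$ and its spatial derivatives. Put $z:=(\hat\ell+\hat R)/x$. Then (\ref{eq-ODE}) gives the system
\be\label{eq-regular}
\begin{aligned}
\partial_{x}\gamma&=-2x\gamma\ell,&\qquad\partial_{x}\tr\ell&=x|\ell|^{2},\\
\partial_{x}\hat\ell&=z+x(\tr\ell)\hat\ell,&\qquad\partial_{x}z&=(\tr\ell)\hat\ell+\mathcal{D}_{\gamma}\ell,
\end{aligned}
\ee
which contains no negative power of $x$. The last equation shows that $z$ is bounded in every $C^{j}(\Sigma)$. Differentiating (\ref{eq-regular}) repeatedly, we find that all mixed derivatives of $\gamma$, $\ell$ and $z$ are bounded. Hence $\gamma$ extends smoothly to $x=0$, where it equals $\gamma_{\infty}$.

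By (\ref{eq-Gauss}), the electric part of $W$ is
\[
\mathcal{E}=x^{2}\hat R+\hat k+O(|k|^{2})=x^{3}z+O(x^{4}).
\]
By the Codazzi equation, the magnetic part is bounded by $cx|Dk|_{\gamma}=O(x^{3})$. Thus $|W|=O(x^{3})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cl-Lipschitz}]
For small $r$, the level sets of $r$ are spacelike. Let $T$ be their unit normal pointing toward $r=0$, which we take as the future direction. Its flow puts the end in the form (\ref{eq-foliation}). The function $\lambda:=(-\bar\g^{-1}(dr,dr))^{1/2}$ is continuous and positive up to $r=0$, and $T(r)=-\lambda r$. So proper time diverges along $T$. The formula for the connection under a conformal change gives
\[
|\nabla T-\lambda\Pi|\leq Cr(1+|\partial\bar\g|)\rightarrow0.
\]
It suffices to show that $\lambda=1$ on $\{r=0\}$, for then $\eta=0$ and Theorem \ref{thm-dS} applies.

Let $\lambda_{0}$ be the value of $\lambda$ at a point $(0,y_{0})$, and put $X:=\nabla_{T}T-(\dv T)T$. As we approach this point, $X=-3\lambda_{0}T+o(1)$ and
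\[
\dv X=\Ric_{\g}(T,T)+\nabla_{\alpha}T^{\beta}\nabla_{\beta}T^{\alpha}-(\dv T)^{2}=-3-6\lambda_{0}^{2}+o(1).
\]
Take a nonzero cut-off function $\chi\geq0$ supported in $(1,2)\times B_{1}$, and set $\chi_{\delta}:=\chi(r/\delta,(y-y_{0})/\delta)$ in local coordinates. Both $|d\chi_{\delta}|$ and the $\g$-volume of its support are bounded as $\delta\rightarrow0$, while $\int_{\M}\chi_{\delta}$ has a positive lower bound. Integrating by parts twice,
\[
\int_{\M}\chi_{\delta}\dv X=3\lambda_{0}\int_{\M}T(\chi_{\delta})+o(1)=-9\lambda_{0}^{2}\int_{\M}\chi_{\delta}+o(1).
\]
Therefore $3+6\lambda_{0}^{2}=9\lambda_{0}^{2}$, and $\lambda_{0}=1$.
\end{proof}

\section{Main Theorems - Milne case}\label{sec-Milne}
\begin{proof}[Proof of Theorem \ref{thm-Milne}]
Let $\kappa=0$. By Propositions \ref{prop-Gauss} and \ref{prop-smooth}, the metric has the form $-d\tau^{2}+\tau^{2}\gamma(\tau)$ in the future of a leaf, and $\gamma(\tau)\rightarrow\gamma_{\infty}$ smoothly. By (\ref{eq-kdecay}) and (\ref{eq-Gauss}), as endomorphisms,
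\[
\Ric_{\gamma}=\tau^{2}\Ric_{g}=-2\Id+O(\tau^{-3/4}).
\]
So $\gamma_{\infty}$ is Einstein with constant $-2$. In dimension three, this means that it has constant curvature $-1$.

The level sets of $\tau$ form a foliation with $\eta=0$. Theorem \ref{thm-decay} therefore applies to it with arbitrarily small $\ep$. Since $\Rm_{\g}=W$, we obtain $|{\Rm_{\g}}|=O(\tau^{-3+\delta})$ for every $\delta>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cl-shear}]
Put $\vartheta:=\frac13\tr K$ and $\ep_{1}:=\ep_{0}/3$, so that $|\hat K|\leq\ep_{1}\vartheta$ for large $t$. The Raychaudhuri equation $\partial_{t}\vartheta=\kappa-\vartheta^{2}-\frac13|\hat K|^{2}$ gives
\[
\kappa-(1+\ep_{1}^{2})\vartheta^{2}\leq\partial_{t}\vartheta\leq\kappa-\vartheta^{2}.
\]
Since $\vartheta>0$ and $\Sigma$ is compact, ODE comparison shows that $|\vartheta/H(t)-1|\leq2\ep_{1}^{2}$ for large $t$, for both values of $\kappa$. The lapse is constant, so
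\[
\eta\leq2\sqrt3\,\ep_{1}^{2}+\ep_{1}(1+2\ep_{1}^{2})<\ep_{0}.
\]
We conclude by Theorem \ref{thm-dS} or Theorem \ref{thm-Milne}.
\end{proof}

\end{document}
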